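\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[colorlinks=true,linkcolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\numberwithin{theorem}{section}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{conj}[theorem]{Conjecture}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\A}{\mathbb{A}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\BM}{\mathrm{BM}}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\wt}{\widetilde}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\ac}{ac}
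\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Spec}{Spec}

\title{A canonical denominator for the local zeta functions of a polynomial}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We attach to every complex polynomial $f$ a polynomial $\beta_f(s)$, defined from the homology ring of the contact loci of $f$ and without a resolution. We prove that it bounds, with multiplicities, the poles of all the local and twisted topological zeta functions of $f$, and of its Igusa zeta functions at almost all primes. For hyperplane arrangements we compute $\beta_f$ exactly.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}
We begin with the zeta functions in question. Let $f$ be a non-constant polynomial on $X=\A^n_\C$, with divisor $D$. Throughout, a log resolution $\mu\colon Y\to X$ of $D$ is projective and is an isomorphism over $X\setminus D$. We write
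\[\mu^*D=\sum_{i\in S}a_iE_i,\qquad K_{Y/X}=\sum_{i\in S}(\nu_i-1)E_i,\qquad E_I^o=\bigcap_{i\in I}E_i\setminus\bigcup_{j\notin I}E_j.\]
Let $\Sigma$ be either $X$ or a closed subset of $D$, and let $e\ge 1$. The \emph{topological zeta function} of $f$ along $\Sigma$, twisted by $e$, is
\[Z^{(e)}_{f,\Sigma}(s)\coloneqq\sum_{\substack{I\subseteq S\\ e\mid a_i\ \forall i\in I}}\chi\big(E_I^o\cap\mu^{-1}(\Sigma)\big)\prod_{i\in I}\frac1{a_is+\nu_i}.\]
It does not depend on $\mu$ \cite{DL92}. With $b_f$ the Bernstein--Sato polynomial, the strong monodromy conjecture takes the following form when multiplicities and twists are included.

\begin{conj}[cf.\ \cite{DL92}]\label{conj:smc}
The product $b_f(s)Z^{(e)}_{f,\Sigma}(s)$ is a polynomial.
\end{conj}

The prediction that poles are roots of $b_f$ is known for reduced plane curves \cite{Loe}. For hyperplane arrangements it was proved by Wu \cite{Wu} and by Davis and Yang \cite{DY}, using the reduction in \cite{BMT}. For general $f$ there are results on special poles: those of high order \cite{Est}, and the remarkable poles \cite{BSZ}.

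A basic difficulty is that most of the candidates $-\nu_i/a_i$ cancel. The cancellation is normally found by computing a residue, which has to be done again for each $\Sigma$, each twist and each kind of zeta function. For archimedean zeta integrals, by contrast, one canonical polynomial, $b_f$, controls all test functions and all characters.

In this paper we construct, for every $f$, a canonical polynomial that plays this role for the zeta functions above. Let $\cX_m$ be the set of arcs $\gamma$ on $X$ with $\ord f(\gamma)=m$, and let $\cX_{m,\Sigma}$ be the subset where $\gamma(0)\in\Sigma$. Let $\bH^j$ denote Borel--Moore homology in real codimension $j$. For a root of unity $\zeta$, let $\cL_\zeta$ be the pullback, under the leading coefficient $\ac f(\gamma)$, of the rank one local system on $\C^*$ with monodromy $\zeta$. Set
\[R=\bigoplus_{m,j}R_m^j,\quad R^j_m\coloneqq\bH^j(\cX_m,\Q),\qquad M_{\Sigma,\zeta}\coloneqq\bigoplus_{m,j}\bH^j(\cX_{m,\Sigma},\cL_\zeta).\]
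Letting two points of a curve collide makes $R$ a graded-commutative ring and $M_{\Sigma,\zeta}$ a module over $R\otimes\C$ (see \S\ref{sec:fusion}).

\begin{theorem}\label{thm:finite}
The $\Q$-algebra $R$ is finitely generated, and every $M_{\Sigma,\zeta}$ is a finitely generated $R\otimes\C$-module.
\end{theorem}

For $\alpha\in\Q_{>0}$, let $I_\alpha$ be the ideal of $R^{\ev}=\bigoplus R_m^{2j}$ generated by the $R_m^{2j}$ with $j\ne\alpha m$. We define
\[\delta_\alpha\coloneqq\dim R^{\ev}/I_\alpha,\qquad \beta_f(s)\coloneqq\prod_\alpha(s+\alpha)^{\delta_\alpha},\]
where $\dim$ is the Krull dimension. Our main result is:

\begin{theorem}\label{thm:main}
Let $f$ be any non-constant polynomial.
\begin{enumerate}
\item For every log resolution, $\beta_f$ divides the least common multiple of the polynomials $\prod_{i\in I}(s+\nu_i/a_i)$ with $E_I^o\neq\emptyset$.
\item The product $\beta_f(s)Z^{(e)}_{f,\Sigma}(s)$ is a polynomial for all $\Sigma$ and all $e$.
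\item Suppose that $f$ and $\Sigma$ are defined over a number field $k$. After a finite extension of $k$, the following holds for almost all non-archimedean completions $K$ of $k$ and all characters $\kappa$ of $\cO_K^\times$. If $s_0$ is a pole of order $r$ of
\[\int_{\{x\in\cO_K^n\,:\,\bar x\in\Sigma\}}\kappa(\ac f(x))\,|f(x)|^s\,|dx|,\]
then $\operatorname{Re}s_0$ is a root of $\beta_f$ of multiplicity at least $r$.
\end{enumerate}
\end{theorem}

So the global, untwisted ring $R$ governs all the local and twisted zeta functions. Each divisor $E_i$ defines a cycle class $z_i\in R_{a_i}^{2\nu_i}$. By \eqref{eq:delta} below, $-\alpha$ is not a root of $\beta_f$ exactly when the $z_i$ with $\nu_i/a_i=\alpha$ are nilpotent modulo the other $z_i$. Finitely many relations in $R$ thus remove a candidate pole from all these zeta functions at once. This can happen for a candidate that occurs on every log resolution (Example \ref{ex:A5}).

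For an edge $W$ of a central arrangement $f=\prod f_i^{d_i}$, let $r_W$ be its codimension and let $d_W=\sum_{f_i|_W\equiv0}d_i$.

\begin{theorem}\label{thm:arr}
Let $f$ be a central hyperplane arrangement, not necessarily reduced. Then $\delta_\alpha$ is the largest length $k$ of a chain of edges
\[\C^n=W_0\supsetneq W_1\supsetneq\dots\supsetneq W_k\]
such that, for each $j\ge1$, we have $r_{W_j}=\alpha d_{W_j}$ and the arrangement induced on $W_{j-1}/W_j$ is irreducible. In particular, the roots of $\beta_f$ are exactly the numbers $-r_W/d_W$ with $W$ a dense edge.
\end{theorem}

By the $n/d$ theorem \cite{Wu,DY}, these numbers are roots of $b_f$. That theorem therefore says precisely that, for arrangements, every root of $\beta_f$ is a root of $b_f$.

We do not prove Conjecture \ref{conj:smc}. Theorem \ref{thm:main} shows that it would follow, together with its $p$-adic analogue in the setting of (3), from the single divisibility $\beta_f\mid b_f$. We do not know whether this divisibility holds in general, and it may be stronger than the conjecture.

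The product we use is not new. It comes from the factorization structure of arc spaces \cite{KV}, which is also used in Lonergan's appendix to \cite{BFN}. Budur \cite{Bud} studies the resulting fusion rings and computes one for hyperplanes. We recall the construction because we need the modules $M_{\Sigma,\zeta}$ and a filtered version. The filtration by an ample exceptional divisor is taken from \cite{BFLN}. Deducing finiteness from a Stanley--Reisner type associated graded follows work on symplectic cohomology \cite{GP}. Our contribution is the finiteness of all the modules $M_{\Sigma,\zeta}$ over the one ring $R$, the polynomial $\beta_f$, and Theorems \ref{thm:main} and \ref{thm:arr}.

\section{Contact Loci and the Fusion Product}\label{sec:fusion}
Let $J_l\simeq(\C[t]/t^l)^n$ be the space of $\gamma\in\C[t]^n$ of degree less than $l$. For a locally closed subset $Z\subseteq J_l$ with a local system $\cL$, put
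\[\bH^j(Z,\cL)\coloneqq H^{\BM}_{2nl-j}(Z,\cL)(-nl).\]
This group is unchanged when $Z$ is replaced by its preimage in $J_{l'}$ for $l'>l$. We always take $l$ large and omit it from the notation. A closed subvariety of $Z$ of codimension $c$ in $J_l$ has a class in $\bH^{2c}(Z)$, of weight $2c$. If $Z$ is smooth of codimension $c$, then $\bH^j(Z,\cL)=H^{j-2c}(Z,\cL)(-c)$.

If $\zeta$ has order $e$, then homology with coefficients in $\cL_\zeta$ is an eigenspace in the homology of the cover $y^e=\ac f(\gamma)$. It therefore has a weight filtration. When everything is defined over a number field containing $\zeta$, its $\ell$-adic version has a Galois action.

Fix an ideal $\fb=(g_0,\dots,g_r)$ whose zero locus lies in $D$. Let $\cX_m^{\ge p}$ and $\cX_m^{=p}$ be the subsets of $\cX_m$ where $\ord\fb(\gamma)\ge p$ and $\ord\fb(\gamma)=p$. Thus $\cX_m^{\ge0}=\cX_m$. Given $(m,p)$ and $(m',p')$, let $\cZ\subseteq J_{l+l'}\times\A^1$ be the reduced locally closed set of pairs $(\gamma,c)$ such that
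\begin{equation}\label{eq:family}
f(\gamma)=t^m(t+c)^{m'}w,\qquad w(0)w(-c)\neq0,\qquad g_k(\gamma)=t^p(t+c)^{p'}h_k
\end{equation}
for polynomials $w,h_0,\dots,h_r$. Its fiber at $c=0$ is $\cX_{m+m'}^{\ge p+p'}$. Over $c\neq0$, Taylor expansion at $t=0$ and at $t=-c$ gives, by the Chinese remainder theorem,
\[\cZ|_{\C^*}\simeq\C^*\times\cX_m^{\ge p}\times\cX_{m'}^{\ge p'}.\]
For $x\in\bH^*(\cX_m^{\ge p})$ and $y\in\bH^*(\cX_{m'}^{\ge p'})$ we define
\[x\cdot y\coloneqq\partial\big([(0,\infty)]\times x\times y\big)\in\bH^*(\cX_{m+m'}^{\ge p+p'}).\]
Here $\partial$ is the boundary map from $\cZ|_{(0,\infty)}$ to the fiber at $0$, with the sign for which a constant family gives the identity. Increasing $l$ or $l'$ pulls $\cZ$ back along a vector bundle, so the product does not depend on them.

There are two variants. First, we may pass to the open subset $\cZ^=$ on which the $h_k$ have no common zero at $0$ or at $-c$. This gives a product for the loci $\cX_m^{=p}$. Second, we may impose $\gamma(0)\in\Sigma$ and use the local system pulled back from $\C^*$ by $w(0)$. For $c>0$, the number $w(0)$ is a positive multiple of $\ac f(\gamma)$, so this local system is identified with $\cL_\zeta$ on the first factor. This gives an action on the groups $\bH^*(\cX_{m,\Sigma}^{\ge p},\cL_\zeta)$, and likewise with $=p$.

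\begin{prop}\label{prop:fusion}
With the notation as above, we have:
\begin{enumerate}
\item The products are associative, graded-commutative and unital, and the actions are module structures.
\item They commute with pushforward along $\cX_m^{\ge p+1}\subseteq\cX_m^{\ge p}$ and with restriction to $\cX_m^{=p}$.
\item If $\zeta^{m'}=1$, then the action of $R_{m'}$ on $M_{\Sigma,\zeta}$ is strictly compatible with the weight filtrations and is Galois equivariant. The same holds for the product of $R$.
\end{enumerate}
\end{prop}
\begin{proof}
Form the analogous family for three points $0,-c_1,-c_2$, over the real sector $0\le c_1\le c_2$. Over the interior it is a product. Near the ray $c_1=0$ it is the product of a two-point family with the third factor. Near the ray $c_1=c_2$ it is the product of the first factor with a two-point family. Hence the boundary of $[\text{interior}]\times x\times y\times z$ on the two open rays is given by $(xy)\times z$ and $x\times(yz)$, with opposite orientations. Taking the boundary again gives zero, so $(xy)z=x(yz)$. The same argument applies when $x$ lies in a module.

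The translation $t\mapsto t-c$ exchanges the two factors and replaces $c$ by $-c$. The positive and negative rays have the same class in $H_1^{\BM}(\C^*)$, which gives graded commutativity. When $m'=p'=0$, the family $\cZ$ is open in the pullback of $\cX_m^{\ge p}$ along the linear projection $J_{l+l'}\times\A^1\to J_l$. So $[\cX_0]$ is a unit. This proves (1).

Part (2) holds because boundary maps commute with proper pushforward and with restriction to open subsets.

For (3), suppose that $e\mid m'$. Rescaling $y$ by $c^{m'/e}$ shows that the cover $y^e=w(0)$ of $\cZ$ is a product over $\C^*$. The action is then the boundary map of this algebraic family applied to $\rho\times x\times y$, where $\rho$ is the class of a ray in $H_1^{\BM}(\C^*)=\Q(0)$. Exterior products and boundary maps are morphisms of mixed Hodge structures and of Galois modules.
\end{proof}

We will compute products by specializing cycles. Let $Z$ and $Z'$ be closed subvarieties of pure dimension in the two factors, and let $\cZ'$ be the closure of $\C^*\times Z\times Z'$ in the family. Then $[Z]\cdot[Z']=[\cZ'_0]$, the divisor of $c$ on $\cZ'$ (cf.\ \cite[Ch.~19]{Ful}). Boundary maps commute with cap products. So if $\xi\in H^*(\cZ',\cL_\zeta)$ restricts on the fiber $c=1$ to the pullback of $\xi_1\in H^*(Z,\cL_\zeta)$, then
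\begin{equation}\label{eq:cap}
(\xi_1\cap[Z])\cdot[Z']=\xi\cap[\cZ'_0].
\end{equation}

\section{The Fusion Product on a Log Resolution}\label{sec:res}
Fix a log resolution $\mu$ such that $\mu^{-1}(\Sigma)$ is $Y$ or a union of divisors $E_i$. We now take for $\fb$ an ideal whose blow-up is $\mu$, so that $Y\subseteq X\times\mathbb P^r$, and write $\fb\cO_Y=\cO_Y(-\sum b_iE_i)$. Let $s_i$ be the canonical section of $\cO_Y(E_i)$.

Every $\gamma\in\cX_m$ has a unique lift $\wt\gamma$ to $Y$. For $v\in\N^S$, let $\cX(v)$ be the set of $\gamma$ with $\ord\wt\gamma^*s_i=v_i$ for all $i$, and put $I(v)=\{i\mid v_i>0\}$. Let $T_I\to E_I^o$ be the fiber product, over $i\in I$, of the line bundles $\cO_Y(E_i)$ with their zero sections removed. For $I=I(v)$, the center of $\wt\gamma$ and the leading coefficients of the $\wt\gamma^*s_i$ define a map
\[\pi\colon\cX(v)\to T_I.\]
Since $f\circ\mu=\prod s_i^{a_i}$, there is a function $\phi_I\colon T_I\to\C^*$ with $\ac f=\phi_I\circ\pi$. We also write $\cL_\zeta$ for the local system on $T_I$ defined by $\phi_I$. The next lemma is essentially contained in \cite{BFLN}.

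\begin{lemma}\label{lm:strata}
The locus $\cX_m^{=p}$ is the disjoint union of the open and closed subsets $\cX(v)$ with $a\cdot v=m$ and $b\cdot v=p$. The set $\cX(v)$ is empty if $E^o_{I(v)}$ is empty. Otherwise it is smooth of codimension $\nu\cdot v$, and $\pi$ is a homotopy equivalence.
\end{lemma}
\begin{proof}
On $\cX_m^{=p}$ the lift is
\[\wt\gamma=\big(\gamma,[t^{-p}g_0(\gamma):\dots:t^{-p}g_r(\gamma)]\big),\]
which depends algebraically on $\gamma$. So each $v_i$ is upper semicontinuous. As $\sum a_iv_i=m$ and all $a_i>0$, each $v_i$ is locally constant.

Let $\cY(v)_l$ be the set of jets modulo $t^l$ on $Y$ with contact orders $v$. It is an iterated affine bundle over $T_{I(v)}$. Indicating the truncation level by a subscript, we have morphisms
\[\cY(v)_{l+p}\xrightarrow{\mu}\cX(v)_{l+p}\xrightarrow{\text{lift}}\cY(v)_l\xrightarrow{\mu}\cX(v)_l.\]
The two composites of consecutive arrows are truncations, hence homotopy equivalences. So all three arrows are homotopy equivalences, and so is $\pi$. The truncation $\cX(v)_{l+p}\to\cX(v)_l$ has a section. Thus $\cX(v)_l$ is a retract of the smooth variety $\cY(v)_l$, and is smooth. Finally, $\cY(v)_l$ has codimension $\sum v_i$, and by \cite[Lem.~3.4]{DL99} the fibers of $\cY(v)_l\to\cX(v)_l$ have dimension $\sum(\nu_i-1)v_i$.
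\end{proof}

By the choice of $\mu$, the condition $\gamma(0)\in\Sigma$ holds either on all of $\cX(v)$ or nowhere on it. Put $G(v)=\bH^*(\cX(v),\cL_\zeta)$ in the first case and $G(v)=0$ in the second. Then
\[G\coloneqq\bigoplus_vG(v)=\bigoplus_{m,p}\bH^*(\cX_{m,\Sigma}^{=p},\cL_\zeta).\]

\begin{lemma}\label{lm:shift}
Multiplication by $[\cX(v')]$ maps $G(v)$ to $G(v+v')$. This map is bijective if $I(v')\subseteq I(v)$.
\end{lemma}
\begin{proof}
Let $\cZ'$ be the closure of $\C^*\times\cX(v)\times\cX(v')$ in $\cZ^=$. In the notation of \eqref{eq:family}, the formula $\wt\gamma=(\gamma,[h_0:\dots:h_r])$ defines a morphism to $Y$ from a neighborhood of the sections $t=0$ and $t=-c$ in $\cZ'\times\A^1$. We shrink this neighborhood so that $w$ is invertible on it.

The subscheme $t^{v_i}(t+c)^{v'_i}=0$ is finite and flat over the reduced variety $\cZ'$. The section $\wt\gamma^*s_i$ vanishes on it over the dense open set $c\ne0$, and therefore everywhere. Thus
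\[\wt\gamma^*s_i=t^{v_i}(t+c)^{v_i'}\varepsilon_i.\]
Since $\prod\varepsilon_i^{a_i}=w$, the sections $\varepsilon_i$ have no zeros. So $\cZ'_0\subseteq\cX(v+v')$, which proves the first assertion.

This inclusion is an equality of sets. Indeed, let $\gamma\in\cX(v+v')$. In analytic coordinates on $Y$ adapted to the $E_i$, the lift of $\gamma$ has components $t^{v_i+v_i'}u_i(t)$ for $i\in I(v+v')$, where $u_i(0)\neq0$. Replace them by $t^{v_i}(t+c)^{v_i'}u_i(t)$ and keep the other components. Then apply $\mu$ and take the remainder modulo $t^l(t+c)^{l'}$. For small $c\neq0$ we get points of $\C^*\times\cX(v)\times\cX(v')$ that tend to $(\gamma,0)$.

Now assume $I(v')\subseteq I\coloneqq I(v)$. Then $\big(\wt\gamma(0),(\varepsilon_i(0))_{i\in I}\big)$ defines a morphism $\Pi\colon\cZ'\to T_I$ with $\phi_I\circ\Pi=w(0)$. On the fiber $c=0$ it is $\pi$, and on the fiber $c=1$ it is $\pi$ applied to the first factor. By \eqref{eq:cap}, for $\xi\in H^*(T_I,\cL_\zeta)$,
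\[\big(\pi^*\xi\cap[\cX(v)]\big)\cdot[\cX(v')]=\pi^*\xi\cap[\cZ'_0].\]
The cycle $[\cZ_0']$ contains each connected component of $\cX(v+v')$ with a positive coefficient. Bijectivity follows from Lemma \ref{lm:strata} and Poincar\'e duality.
\end{proof}

Let $\mathbf 1_i\in\N^S$ be the $i$-th basis vector, and let $z_i\in R_{a_i}^{2\nu_i}$ be the class of the closure of $\cX(\mathbf 1_i)$ in $\cX_{a_i}$. The polynomial ring $A=\C[Z_i\mid i\in S]$ acts on $M=M_{\Sigma,\zeta}$ through $Z_i\mapsto z_i$. Let $F^pM$ be the image of
\[K_p\coloneqq\bigoplus_m\bH^*(\cX_{m,\Sigma}^{\ge p},\cL_\zeta).\]
This filtration is finite in each degree $m$, because $b\cdot v$ is bounded when $a\cdot v=m$.

\begin{prop}\label{prop:finite}
We have $Z_iF^pM\subseteq F^{p+b_i}M$. The $A$-module $\gr_FM$ is finitely generated, and it is killed by $\prod_{i\in I}Z_i$ whenever $E_I^o=\emptyset$. Consequently, $M$ is a finitely generated $A$-module.
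\end{prop}
\begin{proof}
The closure of $\cX(\mathbf 1_i)$ lies in $\cX_{a_i}^{\ge b_i}$, and its class there restricts to $[\cX(\mathbf 1_i)]$ on $\cX_{a_i}^{=b_i}$. These classes make $K=\bigoplus_pK_p$ and $G$ into $A$-modules. The pushforwards $K_{p+1}\to K_p$ and the restrictions give an exact sequence
\[\bigoplus_pK_{p+1}\xrightarrow{\ \sigma\ }K\longrightarrow G,\]
which is $A$-linear by Proposition \ref{prop:fusion}(2). This gives the first assertion. It also shows that $\gr_FM$ is a quotient of the submodule $\operatorname{coker}\sigma$ of $G$.

By Lemma \ref{lm:shift}, $G$ is generated by the finite-dimensional spaces $G(v)$ with $v\in\{0,1\}^S$. By Lemmas \ref{lm:strata} and \ref{lm:shift}, it is killed by the stated monomials. Since $A$ is Noetherian, both properties pass to $\gr_FM$. Lifts of homogeneous generators of $\gr_FM$ generate $M$, because the filtration is finite in each degree.
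\end{proof}

\section{Proof of the main results}\label{sec:proof}

\begin{proof}[Proof of Theorem \ref{thm:finite}]
Proposition \ref{prop:finite} with $\Sigma=X$ and $\zeta=1$ shows that $R$ is finite over its subalgebra $B=\Q[z_i\mid i\in S]$, for every log resolution. So $R$ is finitely generated. Given $\Sigma$, choose a resolution adapted to it as in \S\ref{sec:res}. Then $M_{\Sigma,\zeta}$ is finite over $B\otimes\C$, and hence over $R\otimes\C$.
\end{proof}

We next show that $\delta_\alpha$ can be computed on a subalgebra. For a bigraded subalgebra $B\subseteq R^{\ev}$, define the ideal $I_\alpha(B)$ in the same way as $I_\alpha$.

\begin{lemma}\label{lm:sub}
If $B$ is finitely generated and $R$ is finite over $B$, then $\delta_\alpha=\dim B/I_\alpha(B)$.
\end{lemma}
\begin{proof}
Let $N$ be a denominator of $\alpha$, and let $\mathbb G_m$ act on $R_m^{2j}$ with weight $N(j-\alpha m)$. The ideals $I_\alpha$ and $I_\alpha(B)$ define the fixed loci in $\Spec R^{\ev}$ and $\Spec B$. The map $\Spec R^{\ev}\to\Spec B$ is finite, surjective and equivariant. As $\mathbb G_m$ is connected, a point is fixed if and only if its image is.
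\end{proof}

For $B=\Q[z_i]$, the ideal $I_\alpha(B)$ is generated by the $z_i$ with $\nu_i\neq\alpha a_i$. Therefore
\begin{equation}\label{eq:delta}
\delta_\alpha=\dim B/(z_i\mid \nu_i\neq\alpha a_i).
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:main}]
(1) Take $M=R\otimes\C$, and let $\mathfrak a\subseteq A$ be generated by the $Z_i$ with $\nu_i\ne\alpha a_i$. By \eqref{eq:delta}, $\delta_\alpha$ is the dimension of the module $M/\mathfrak aM$. This dimension is determined by the Hilbert function for the grading by $m$. The module $\gr_F(M/\mathfrak aM)$ has the same Hilbert function and is a quotient of $\gr_FM/\mathfrak a\gr_FM$. By Proposition \ref{prop:finite}, the latter is supported on the coordinate subspaces $\C^I\subseteq\Spec A$ such that $E_I^o\neq\emptyset$ and $\nu_i=\alpha a_i$ for all $i\in I$. Hence $\delta_\alpha$ is at most the largest such $|I|$.

(2) Fix $\alpha$, a root of unity $\zeta$ of order $e$, and a resolution adapted to $\Sigma$. Let $M=M_{\Sigma,\zeta}=\bigoplus_mM_m$. The quotient in \eqref{eq:delta} has a homogeneous system of $\delta_\alpha$ parameters. Lift them to homogeneous polynomials in the $z_i$ with $\nu_i=\alpha a_i$, add the remaining $z_i$, and raise all these elements to the $e$-th power. We obtain elements $\theta_k\in B\cap R_{m_k}^{2j_k}$, for $1\le k\le N$, such that:
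\begin{itemize}
\item each $m_k$ is a positive multiple of $e$;
\item $j_k=\alpha m_k$ for exactly $\delta_\alpha$ indices $k$;
\item $B$ is finite over $\Q[\theta_1,\dots,\theta_N]$, so $M$ is finite over $\C[\theta_1,\dots,\theta_N]$.
\end{itemize}

For a graded space $H$ with a weight filtration, put
\[\operatorname{w}(H)=\sum_{j,k}(-1)^j\dim\gr^W_kH^j\cdot u^k,\]
and let $Z(u,T)=\sum_m\operatorname{w}(M_m)T^m$. The Koszul complex of $\theta_1,\dots,\theta_N$ on $M$ has finite-dimensional homology. By Proposition \ref{prop:fusion}(3), its differentials are strictly compatible with weights, once the $k$-th Koszul generator is given weight $2j_k$. Taking Euler characteristics gives
\begin{equation}\label{eq:koszul}
Z(u,T)\prod_{k=1}^N\big(1-u^{2j_k}T^{m_k}\big)=P(u,T)\in\Z[u,T].
\end{equation}

On the other hand, $\operatorname{w}$ is additive over stratifications. So Lemma \ref{lm:strata} gives
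\begin{equation}\label{eq:resolution}
Z(u,T)=\sum_{I\,:\,E_I^o\subseteq\mu^{-1}(\Sigma)}\operatorname{w}\big(H^*(T_I,\cL_\zeta)\big)\prod_{i\in I}\frac{u^{2\nu_i}T^{a_i}}{1-u^{2\nu_i}T^{a_i}}.
\end{equation}
If $e\nmid a_i$ for some $i\in I$, then $\cL_\zeta$ is nontrivial on the torus fibers of $T_I\to E_I^o$, and the cohomology vanishes. Otherwise $\cL_\zeta$ descends to a rank one local system on $E_I^o$. In that case the coefficient in \eqref{eq:resolution} is $(1-u^2)^{|I|}$ times a polynomial whose value at $u=1$ is $\chi(E_I^o)$. It follows that, for $s>0$,
\[\lim_{h\to0}Z\big(\exp(-h/2),\exp(-hs)\big)=Z^{(e)}_{f,\Sigma}(s).\]
Make the same substitution in \eqref{eq:koszul} and compare the coefficients of $h^N$. On the right we get a polynomial in $s$. On the left we get $Z^{(e)}_{f,\Sigma}(s)\prod_k(m_ks+j_k)$. So the order of the pole of $Z^{(e)}_{f,\Sigma}$ at $-\alpha$ is at most $\delta_\alpha$. This proves (2).

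(3) Enlarge $k$ so that the resolution and the $E_i$ are defined over $k$, and so that $k$ contains the $a_i$-th roots of unity for all $i$. Let $q$ be the cardinality of the residue field of $K$. We use Denef's formula \cite[Thms.~2.1 and 2.2]{Den}, which holds for almost all $K$. It says that the integral has no poles unless $\kappa$ factors through $\mathbb F_q^\times$ and its order $e$ divides some $a_i$. In that case the integral equals
\[\sum_{I\,:\,E_I^o\subseteq\mu^{-1}(\Sigma)}q^{-n}\sum_{y\in T_I(\mathbb F_q)}\kappa(\phi_I(y))\prod_{i\in I}\frac{q^{-\nu_i-a_is}}{1-q^{-\nu_i-a_is}}.\]
Only finitely many $e$ and $\alpha$ have to be considered. By Proposition \ref{prop:fusion}(3), the identities \eqref{eq:koszul} and \eqref{eq:resolution} also hold with coefficients in the Grothendieck ring of $\ell$-adic Galois representations of $k$. There $\operatorname{w}$ is replaced by the Euler characteristic and $u^2$ by $\overline{\Q}_\ell(-1)$. Take traces of the arithmetic Frobenius of $K$, and put $T=q^{-s}$. Each $T_I$ is smooth of dimension $n$. So Poincar\'e duality and the Lefschetz trace formula turn \eqref{eq:resolution} into Denef's formula, for a suitable $\zeta$ of order $e$. By \eqref{eq:koszul}, the integral becomes a polynomial in $q^{-s}$ after multiplication by $\prod_k(1-q^{-j_k-m_ks})$. Each factor has only simple zeros, and exactly $\delta_\alpha$ of the factors have zeros on the line $\operatorname{Re}s=-\alpha$. This proves (3).
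\end{proof}

\begin{example}\label{ex:A5}
Let $f=y(y-x^3)$. The exceptional curves $E_1,E_2,E_3$ of the minimal log resolution have $(a_i,\nu_i)=(2,2),(4,3),(6,4)$. So $-3/4$ is a candidate pole on every log resolution.

The orders of the two factors of $f$ are locally constant on $\cX_m$, and they add under the product. Hence $z_2^6\in R_{24}^{36}$ is supported on the open and closed subset of $\cX_{24}$ where both factors have order $12$. This subset is smooth of codimension $16$. It is the product of an affine space with the affine surface $U=\{f\neq0\}$, whose coordinates are the coefficients of $t^4$ in $x$ and of $t^{12}$ in $y$. Thus $z_2^6\in H^4(U)=0$.

By \eqref{eq:delta} and Theorem \ref{thm:main}(1), $\beta_f$ divides $(s+1)(s+\frac23)$. Equality holds by Theorem \ref{thm:main}(2), since $Z^{(1)}_{f,\{0\}}(s)=(s+2)/\big((s+1)(3s+2)\big)$.
\end{example}

\begin{proof}[Proof of Theorem \ref{thm:arr}]
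Write $f=\prod_{i\in H}f_i^{d_i}$ with pairwise non-proportional linear forms $f_i$, and let $\mathsf M$ be their matroid. For $j\in\N^H$, let $V_j$ be the linear space of arcs with $\ord f_i(\gamma)\ge j_i$ for all $i$. Let $U_j\subseteq V_j$ be the open subset where equality holds for all $i$. The nonempty $U_j$ with $d\cdot j=m$ are the connected components of $\cX_m$ (cf.\ \cite{BT}).

Let $P\subseteq\mathbb R^H$ be the convex hull of the indicator vectors of the independent sets of $\mathsf M$, and let $P_j$ be the face on which $j$ is maximal. By the greedy algorithm,
\[\rho(j)\coloneqq\operatorname{codim}V_j=\sum_{k\ge1}\rk\{i\mid j_i\ge k\}=\max_{x\in P}\,j\cdot x.\]
The set $U_j$ is nonempty if and only if every set $\{i\mid j_i\ge k\}$ is a flat. Equivalently, $P_j$ lies in no coordinate hyperplane. The normal cones of the faces of $P$ with this property form a fan $\Delta$ in $\mathbb R^H_{\ge0}$. Thus the nonempty $U_j$ are indexed by the lattice points of $\Delta$.

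For $c\ne0$, the conditions $t^{j_i}(t+c)^{j'_i}\mid f_i(\gamma)$ define a linear space of codimension $\rho(j)+\rho(j')$. Its limit in the Grassmannian as $c\to0$ is a linear subspace $V\subseteq V_{j+j'}$, and
\[[U_j]\cdot[U_{j'}]=[V\cap U_{j+j'}].\]
If $V\neq V_{j+j'}$, then $[V]$ is already zero in the Borel--Moore homology of $V_{j+j'}$. We have $V=V_{j+j'}$ exactly when $\rho(j+j')=\rho(j)+\rho(j')$, that is, when $P_{j+j'}=P_j\cap P_{j'}$. Therefore
\[[U_j]\cdot[U_{j'}]=\begin{cases}[U_{j+j'}]&\text{if $j$ and $j'$ lie in a common cone of $\Delta$,}\\0&\text{otherwise.}\end{cases}\]

Let $B\subseteq R$ be the subalgebra spanned by the $[U_j]$. Blowing up the dense edges gives a log resolution whose divisors $E_W$ have $(a,\nu)=(d_W,r_W)$ \cite[Thm.~3.1]{STV}. Let $j$ be the indicator vector of the hyperplanes containing $W$. Then $\cX(\mathbf 1_W)\subseteq U_j$, and both have codimension $r_W$, so $z_W=[U_j]$. Hence $R$ is finite over $B$, and Lemma \ref{lm:sub} applies.

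The scheme $\Spec B$ is the union of the toric varieties $\Spec\Q[\sigma\cap\Z^H]$ for $\sigma\in\Delta$. It has one torus orbit of dimension $\dim\sigma$ for each cone $\sigma$. The points of this orbit are fixed by the group in Lemma \ref{lm:sub} if and only if $\rho(j)=\alpha\, d\cdot j$ on $\sigma$. So $\delta_\alpha$ is the largest dimension of such a cone.

It remains to describe these cones. Let $j$ lie in the relative interior of $\sigma$, and let $F_1\subsetneq\dots\subsetneq F_k$ be the nonempty flats of the form $\{i\mid j_i\ge c\}$ with $c>0$. Put $F_0=\emptyset$. Then $P_j$ is the product of the base polytopes of the minors $(\mathsf M|F_i)/F_{i-1}$ and the independence polytope of $\mathsf M/F_k$. The last factor has full dimension, as $\mathsf M/F_k$ has no loops. The affine span of a base polytope is defined by the equations $\sum_{i\in C}x_i=\rk C$, one for each connected component $C$ of the matroid \cite[Prop.~2.4]{FS}.

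Thus the indicator vectors of the components $C$ of these minors form a basis of the span of $\sigma$. The linear extension of $\rho|_\sigma$ takes on $C$ the value $\rk C$, computed in the minor. So the condition on $\sigma$ is that $\rk C=\alpha\sum_{i\in C}d_i$ for every $C$. Adding the components one at a time refines $F_\bullet$ to a chain of $\dim\sigma$ flats with connected successive minors. The corresponding edges form a chain as in the theorem. Conversely, given such a chain of length $k$, the sum of the indicator vectors of its flats lies in the relative interior of a $k$-dimensional cone satisfying the condition.
\end{proof}

\begin{thebibliography}{BFLN}

\bibitem[BFN]{BFN} A.~Braverman, M.~Finkelberg, and H.~Nakajima, \emph{Ring objects in the equivariant derived Satake category arising from Coulomb branches}, with an appendix by G.~Lonergan, arXiv:1706.02112.

\bibitem[Bud]{Bud} N.~Budur, \emph{Loops and mirrors}, arXiv:2611.14110.

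\bibitem[BFLN]{BFLN} N.~Budur, J.~Fern\'andez de Bobadilla, Q.~T.~L\^e, and H.~D.~Nguyen, \emph{Cohomology of contact loci}, arXiv:1911.08213.

\bibitem[BMT]{BMT} N.~Budur, M.~Musta\c t\u a, and Z.~Teitler, \emph{The monodromy conjecture for hyperplane arrangements}, Geom. Dedicata \textbf{153} (2011), 131--137.

\bibitem[BSZ]{BSZ} N.~Budur, Q.~Shi, and H.~Zuo, \emph{The monodromy conjecture for remarkable poles}, arXiv:2611.30999.

\bibitem[BT]{BT} N.~Budur and T.~Q.~Tue, \emph{On contact loci of hyperplane arrangements}, arXiv:2002.08480.

\bibitem[DY]{DY} D.~Davis and R.~Yang, \emph{Multivariate $V$-filtrations and the Strong Monodromy Conjecture for hyperplane arrangements}, arXiv:2605.25314.

\bibitem[Den]{Den} J.~Denef, \emph{Local zeta functions and Euler characteristics}, Duke Math. J. \textbf{63} (1991), 713--721.

\bibitem[DL92]{DL92} J.~Denef and F.~Loeser, \emph{Caract\'eristiques d'Euler--Poincar\'e, fonctions z\^eta locales et modifications analytiques}, J. Amer. Math. Soc. \textbf{5} (1992), 705--720.

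\bibitem[DL99]{DL99} J.~Denef and F.~Loeser, \emph{Germs of arcs on singular algebraic varieties and motivic integration}, Invent. Math. \textbf{135} (1999), 201--232.

\bibitem[Est]{Est} A.~Esterov, \emph{The monodromy conjecture for high order poles, and norms of residue antiderivatives}, arXiv:2610.22111.

\bibitem[FS]{FS} E.~M.~Feichtner and B.~Sturmfels, \emph{Matroid polytopes, nested sets and Bergman fans}, Port. Math. \textbf{62} (2005), 437--468.

\bibitem[Ful]{Ful} W.~Fulton, \emph{Intersection theory}, 2nd ed., Springer, 1998.

\bibitem[GP]{GP} S.~Ganatra and D.~Pomerleano, \emph{Symplectic cohomology rings of affine varieties in the topological limit}, Geom. Funct. Anal. \textbf{30} (2020), 334--456.

\bibitem[KV]{KV} M.~Kapranov and E.~Vasserot, \emph{Vertex algebras and the formal loop space}, Publ. Math. IH\'ES \textbf{100} (2004), 209--269.

\bibitem[Loe]{Loe} F.~Loeser, \emph{Fonctions d'Igusa $p$-adiques et polyn\^omes de Bernstein}, Amer. J. Math. \textbf{110} (1988), 1--21.

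\bibitem[STV]{STV} V.~Schechtman, H.~Terao, and A.~Varchenko, \emph{Local systems over complements of hyperplanes and the Kac--Kazhdan conditions for singular vectors}, J. Pure Appl. Algebra \textbf{100} (1995), 93--102.

\bibitem[Wu]{Wu} L.~Wu, \emph{The strong monodromy conjecture for hyperplane arrangements}, arXiv:2605.25335.

\end{thebibliography}
\end{document}
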